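\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=0.9in]{geometry}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[lemma]{Example}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\UH}{\mathbb{H}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Optimal stability bound on Lipschitz domains]{The Optimal Stability Bound for 2D Helmholtz Equations on Lipschitz Domains with Arbitrary Mixed Boundary Conditions}
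\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the Helmholtz equation with wavenumber $k$ on a bounded planar Lipschitz domain whose boundary is divided in an arbitrary way into Dirichlet, Neumann, and impedance parts. Assuming only that the impedance part contains a fixed arc, we prove that the solution operator has norm at most $e^{Ck}$, where $C$ depends neither on $k$ nor on the division of the boundary. An example shows that this rate is attained. The same bound holds for scattering by any planar Lipschitz obstacle that is sound-soft, sound-hard, or a mixture of the two. Earlier bounds of this form require a smoother boundary or an extra geometric condition. Our proof replaces boundary Carleman estimates by a mean value inequality for the logarithm of a vector-valued amplitude of the solution, together with a conformal map that is adapted to the solution and straightens the mixed boundary conditions.
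\end{abstract}

\maketitle

\section{Introduction and Motivations}

Let $\Omega\subset\R^2$ be a bounded connected Lipschitz domain. We study the Helmholtz equation
\begin{equation}\label{helm}
\Delta u+k^2u=-f\quad\text{in }\Omega
\end{equation}
with wavenumber $k>0$ and the mixed boundary conditions
\begin{equation}\label{bc}
u=g_D\ \text{ on }\Gamma_D,\qquad
\tfrac{\partial u}{\partial\nu}=g_N\ \text{ on }\Gamma_N,\qquad
\tfrac{\partial u}{\partial\nu}-iku=g_R\ \text{ on }\Gamma_R,
\end{equation}
where $\nu$ is the outward unit normal. We fix a nonempty open arc $\Gamma_0\subset\partial\Omega$, which may be as short as we like, and allow every partition of $\partial\Omega$ into measurable sets such that
\begin{equation}\label{config}
\partial\Omega=\Gamma_D\cup\Gamma_N\cup\Gamma_R,\qquad
\Gamma_D\text{ is relatively open},\qquad \Gamma_0\subset\Gamma_R.
\end{equation}
In particular, $\Gamma_D$ and $\Gamma_N$ may be empty, and they may alternate infinitely often.

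The norm of the solution operator of \eqref{helm}--\eqref{bc} enters the resolution conditions and the error estimates of numerical methods. Han and Michelle \cite{HM22} determined its growth in $k$ for the unit square with one boundary condition on each side. They found powers of $k$ up to $k^2$, and they showed that the power is sensitive to the placement of the conditions. This raises the general question that we answer here: how large can the norm be for an arbitrary Lipschitz domain and an arbitrary placement? We prove that it is at most $e^{Ck}$, uniformly over all placements \eqref{config}. No better rate holds in general.

Most of the known wavenumber-explicit bounds on nonsmooth domains come from Rellich-type identities. These cover the pure impedance problem \cite{M95,S14}, and they cover mixed and exterior problems under sign conditions on the boundary \cite{CSGS20,H07}. For general Lipschitz domains with mixed conditions, Graham and Sauter \cite{GS20} proved well-posedness by unique continuation, which gives no rate in $k$. Rates that need no assumption on the rays go back to Lebeau and Robbiano \cite{LR97} for interior problems and to Burq \cite{B98} for obstacles. They obtained $e^{Ck}$ for smooth boundaries by Carleman estimates. Cornilleau and Robbiano \cite{CR14} treated a smooth junction between the Dirichlet and Neumann parts of a smooth boundary. Exponential estimates for eigenfunctions are also known for $W^{2,\infty}$ boundaries with a pure Dirichlet or a pure Neumann condition \cite{BM23}, and for locally star-shaped Lipschitz domains with a pure Dirichlet condition \cite{AEWZ14}. Some regularity is necessary, because the resolvent outside a general compact set can grow arbitrarily fast \cite{SC26}. As far as we know, the bound $e^{Ck}$ on all planar Lipschitz domains is new for each of the Dirichlet, Neumann, and mixed conditions, and its uniformity in the placement is new even for smooth domains.

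The difficulty is to carry smallness of a solution from the interior to a rough boundary. Iterating interior estimates down to distance $1/k$ loses a power of $k$ in the exponent. We avoid this loss in two steps. First, we attach to a real solution $u$ a sequence-valued function $U$ for which $\nabla\log|U|$ is within distance $k$ of a vector field with nonnegative divergence. Second, we modify one entry of $U$ within a wavelength of the boundary so that this vector field has no boundary flux. The modification uses a conformal map built from critical points of the solution on the Neumann arcs, and it costs a bounded amount per wavelength. The result is a mean value inequality for $\log|U|$ with error $O(k)$, valid up to the boundary.

Several of our tools are borrowed. The splitting of $u$ that defines $U$ comes from Vekua's theory \cite{V67}, and the system satisfied by $U$ is of the type studied in \cite{ABK98}. Dividing by a positive solution is a familiar step in planar unique continuation \cite{KSW15,LMNN25}. Our conformal map is a comb map as in \cite{MO75}, and the way we vary eigenvalues with a parameter is inspired by \cite{Ha10}. The passage from an interior estimate to the exterior resolvent follows the scheme of \cite{B98}.

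Section~\ref{sec:main} states the stability bounds, shows their sharpness, and formulates the estimates behind them. Section~\ref{sec:proofs} contains the proofs.

\section{Main Results on Optimal Stability Bounds}\label{sec:main}

We write $\|\cdot\|_{s,X}$ for the norm of $H^s(X)$, so that $\|\cdot\|_{0,X}$ is the $L^2$ norm. Let
\[
\cH:=\{v\in H^1(\Omega): v=0\text{ a.e.\ on }\Gamma_D\},
\]
and let $\cH'$ be its antidual with respect to $\|\cdot\|_{1,\Omega}$. Define $P:\cH\to\cH'$ by
\[
\langle Pu,v\rangle:=\int_\Omega(\nabla u\cdot\nabla\bar v-k^2u\bar v).
\]
For $g_D=0$, problem \eqref{helm}--\eqref{bc} asks for $u\in\cH$ with
\begin{equation}\label{weak}
\langle Pu,v\rangle-ik\int_{\Gamma_R}u\bar v=F(v)\qquad\forall\,v\in\cH,
\end{equation}
where $F(v)=\int_\Omega f\bar v+\int_{\Gamma_N}g_N\bar v+\int_{\Gamma_R}g_R\bar v$. Throughout, $k_0>0$ is fixed and $k\ge k_0$. Hence constants and powers of $k$ can be absorbed into a factor $e^{Ck}$.

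\subsection{Stability bounds for interior problems}

\begin{theorem}\label{thm:int}
There is a constant $C$, depending only on $\Omega$, $\Gamma_0$, and $k_0$, with the following property. For every partition \eqref{config}, every $k\ge k_0$, and every $F\in\cH'$, problem \eqref{weak} has a unique solution, and $\|u\|_{1,\Omega}\le e^{Ck}\|F\|_{\cH'}$. Consequently, if $g_D\in H^{1/2}(\partial\Omega)$ and the other data are square integrable, then the solution of \eqref{helm}--\eqref{bc} satisfies
\begin{equation}\label{main}
\|\nabla u\|_{0,\Omega}+k\|u\|_{0,\Omega}\le e^{Ck}\big(\|f\|_{0,\Omega}+\|g_D\|_{1/2,\partial\Omega}+\|g_N\|_{0,\Gamma_N}+\|g_R\|_{0,\Gamma_R}\big).
\end{equation}
\end{theorem}

The classical whispering gallery modes show that the rate in \eqref{main} cannot be improved.

\begin{example}\label{ex}
In polar coordinates let $\Omega=\{1<\rho<8,\ 0<\theta<\pi\}$. Let $\Gamma_R$ be the inner arc, $\Gamma_D$ the outer arc, and $\Gamma_N$ the two segments. For a large integer $m$, let $8k$ be the first positive zero of the Bessel function $J_m$, and put $\psi(\rho)=J_m(k\rho)$. Then $k^2$ is the lowest eigenvalue of $-\partial_\rho^2-\rho^{-1}\partial_\rho+m^2\rho^{-2}$ on $(0,8)$. A test function supported in $(6,8)$ shows that $m^2/64\le k^2\le m^2/36+C$. Thus $\frac14m^2\psi\le(\rho\partial_\rho)^2\psi\le m^2\psi$ on $(0,4)$. Comparison and integration give
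\[
\psi(\rho)+\frac{\rho|\psi'(\rho)|}{2m}\le2\Big(\frac{\rho}{\rho'}\Big)^{m/2}\psi(\rho'),\qquad 0<\rho\le\rho'\le4.
\]
Let $\zeta$ be smooth, with $\zeta=0$ near $\rho=1$ and $\zeta=1$ for $\rho\ge2$. Then $u=\zeta(\rho)\psi(\rho)\cos m\theta$ has zero boundary data, and its source term is supported in $\rho\le2$. Taking $\rho'\in[3,4]$, we obtain $\|u\|_{0,\Omega}\ge e^{ck}\|f\|_{0,\Omega}$ with $c>0$ independent of $m$.
\end{example}

Theorem~\ref{thm:int} extends the logarithmic energy decay of \cite{LR97} to all planar Lipschitz domains.

\begin{cor}\label{cor:wave}
Assume \eqref{config} and $\Gamma_D\ne\emptyset$. Let $\mathcal A$ be the generator on $\cH\times L^2(\Omega)$ of the wave equation $\phi_{tt}=\Delta\phi$ with $\phi=0$ on $\Gamma_D$, $\partial_\nu\phi=0$ on $\Gamma_N$, and $\partial_\nu\phi+\phi_t=0$ on $\Gamma_R$. Then $\|e^{t\mathcal A}\mathcal A^{-1}\|=O(1/\log t)$ as $t\to\infty$.
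\end{cor}

\subsection{Stability bounds for exterior problems}

Let $\Omega_+\subset\R^2$ be a connected Lipschitz domain whose complement is a compact subset of the disc $B_R=\{|x|<R\}$.

\begin{theorem}\label{thm:ext}
There is a constant $C$, depending only on $\Omega_+$, $R$, and $k_0$, with the following property. Let $\Gamma_D\subset\partial\Omega_+$ be relatively open, let $k\ge k_0$, and let $f\in L^2(\Omega_+)$ be supported in $B_R$. Let $u$ be the outgoing solution of $\Delta u+k^2u=-f$ in $\Omega_+$ with $u=0$ on $\Gamma_D$ and $\frac{\partial u}{\partial\nu}=0$ on the rest of $\partial\Omega_+$. Then
\[
\|\nabla u\|_{0,\Omega_+\cap B_R}+k\|u\|_{0,\Omega_+\cap B_R}\le e^{Ck}\|f\|_{0,\Omega_+}.
\]
\end{theorem}

This rate is also optimal. It is attained by sound-soft obstacles with an elliptical cavity \cite[Section 2.5]{BCGLL11}.

\subsection{Propagation of smallness up to the boundary}

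Both theorems follow from an estimate in which no impedance condition appears.

\begin{theorem}\label{thm:obs}
Let $\omega$ be a disc with closure in $\Omega$. There is a constant $C$, depending only on $\Omega$, $\omega$, and $k_0$, such that for every relatively open $\Gamma_D\subset\partial\Omega$ and every $k\ge k_0$,
\begin{equation}\label{obs}
\|u\|_{1,\Omega}\le e^{Ck}\big(\|Pu\|_{\cH'}+\|u\|_{0,\omega}\big)\qquad\forall\,u\in\cH.
\end{equation}
\end{theorem}

The heart of its proof is a local statement. Let $\gamma:\R\to\R$ be Lipschitz with constant $L$ and $\gamma(0)=0$. For $z=x+iy$ put $t=y-\gamma(x)$, and define
\[
D:=\{t>0\},\qquad Q_s:=\{|x|<s,\ 0<t<s\},\qquad\Sigma_s:=\{|x|<s,\ t=0\}.
\]
Let $E\subset\partial D$ be a finite, possibly empty, union of closed arcs of positive length. By a \emph{local solution} we mean a real function $u\in H^1(Q_4)$ that vanishes on $E\cap\Sigma_4$ and satisfies $\int\nabla u\cdot\nabla\phi=k^2\int u\phi$ for all $\phi\in H^1(Q_4)$ that vanish on $E\cap\Sigma_4$ and near $\partial Q_4\setminus\Sigma_4$.

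\begin{prop}\label{prop:local}
There are $s,t_0\in(0,1)$ depending only on $L$ such that the following holds for every $\delta>0$ that is small enough in terms of $L$ and $k_0$. If $k\ge k_0$, $0<\eps\le1$, and $u$ is a local solution with
\[
\|u\|_{0,Q_4}\le1,\qquad\|u\|_{0,Q_4\cap\{t>t_0/2\}}\le\eps,
\]
then $|u(z_0)|\le e^{Ck}\eps^{1/16}$ for all $z_0\in Q_s$ with $t(z_0)\ge4\delta/k$. The constant $C$ depends only on $L$, $k_0$, and $\delta$. In particular, it does not depend on $E$.
\end{prop}

We end this section with a remark on scope. Our bounds describe the worst case, and special geometries such as those in \cite{H07,HM22} admit much better ones. The proof is two-dimensional. It also uses that the coefficients are constant, and some such restriction is needed: for bounded real potentials of size $k^2$, even the interior estimates have $k\sqrt{\log k}$ in the exponent \cite{LMNN25}, and the logarithm cannot be removed \cite{KX26}.

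\section{Proofs of the Main Results}\label{sec:proofs}

We first prove Proposition~\ref{prop:local}. Until its proof is complete, constants depend only on $L$, $k_0$, and $\delta$. We write $\partial=\frac12(\partial_x-i\partial_y)$, $\db=\frac12(\partial_x+i\partial_y)$, and $\kappa=k/2$, so that $\partial\db u=-\kappa^2u$.

Let $w$ map $D$ conformally onto the upper half-plane $\UH$, with $w(\infty)=\infty$, $w(0)=0$, and $|w(i)|=1$. Then $|\arg w'|\le\arctan L$ \cite{K80}. Since $D$ is a quasidisc, $w$ extends to a quasiconformal homeomorphism of $\C$ whose distortion is bounded in terms of $L$. We use three standard consequences \cite{AIM09}.
\begin{enumerate}
\item[(W1)] The map $w$ is quasisymmetric: $|z-z_0|\le M|\tilde z-z_0|$ implies $|w(z)-w(z_0)|\le C(L,M)|w(\tilde z)-w(z_0)|$.
\item[(W2)] The maps $w$ and $w^{-1}$ are H\"older continuous on each disc centered at $0$, with constants depending only on $L$ and the radius.
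\item[(W3)] For some $q>1$, the function $|dz/dw|^2$ is in $L^q$ on bounded subsets of $\UH$.
\end{enumerate}
By (W2) we can choose $\varrho>0$ and $s,t_0\in(0,1)$, depending only on $L$, such that
\begin{equation}\label{choice}
\UH\cap B(0,2\varrho)\subset w(Q_1),\qquad w(Q_s)\subset B(0,\tfrac\varrho4),\qquad t\ge t_0\ \text{ on }\ w^{-1}\big(B(\tfrac{i\varrho}2,\tfrac\varrho4)\big).
\end{equation}
Put $r:=\delta/k$, where $\delta\le1/8$ is so small that $10\delta/k_0\le\min\{s,t_0\}$. The \emph{layer} is the set $Q_2\cap\{t<2r\}$. The \emph{cells} are those sets
\[
\cC_j:=\{jr\le x<(j+1)r,\ 0<t<2r\},\qquad j\in\mathbb Z,
\]
that meet $Q_1$. There are at most $Ck$ cells.

Our first lemma constructs the vector-valued amplitude.

\begin{lemma}\label{lem:ladder}
There are smooth functions $u_1,u_0,u_{-1},\dots$ on $Q_4$ with $u=2\Re u_0$ and
\begin{equation}\label{ladder}
u_1=\kappa^{-1}\partial u+\overline{u_{-1}},\qquad
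\partial u_m=\kappa u_{m+1}\ \ (m\le0),\qquad
\db u_m=-\kappa u_{m-1}\ \ (m\le1).
\end{equation}
The function $W:=(\eps e^{iky},u_0,u_{-1},\dots)$ is smooth with values in $\ell^2$, belongs to $H^1(Q_2;\ell^2)$, and satisfies
\begin{equation}\label{gradW}
|W|\ge\eps,\qquad|\nabla W|\le C(|\nabla u|+k|W|).
\end{equation}
Moreover, $U:=(u_1,W)$ satisfies
\begin{equation}\label{sizeU}
|U|\le e^{Ck}t^{-2}\ \text{ in }Q_2,\qquad|U|\le e^{Ck}\eps\ \text{ in }Q_2\cap\{t\ge t_0\}.
\end{equation}
\end{lemma}

\begin{proof}
Write $u_0=u/2+i\tilde u$ with $\tilde u$ real, and let the first formula in \eqref{ladder} define $u_1$. Consider the equations
\[
du_m=\kappa(u_{m+1}\,dz-u_{m-1}\,d\bar z),\qquad m\le0.
\]
The real part of the equation for $m=0$ holds identically. What remains is a real-affine total differential system for $(\tilde u,u_{-1},u_{-2},\dots)\in\R\times\ell^2$, with bounded constant linear part and smooth inhomogeneity. Its integrability conditions are $\db u_{m+1}+\partial u_{m-1}=0$ for $m\le0$, with the derivatives computed from the system. For $m\le-1$ they read $-\kappa u_m+\kappa u_m=0$. For $m=0$ we have
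\[
\db u_1=-\kappa u+\kappa\overline{u_0}=-\kappa u_0=-\partial u_{-1}.
\]
Since $Q_4$ is simply connected, the Frobenius theorem gives a solution that vanishes at the point $2i$. This proves \eqref{ladder} and \eqref{gradW}.

Now apply Gronwall's inequality along the path that starts at $2i$, follows $\{t=2\}$, and then descends vertically. Since $\nabla u\in L^2$, we get $W\in H^1(Q_2;\ell^2)$. Interior estimates give $|u|+|\nabla u|\le C(k+1/t)^2$ in $Q_3$, and $|u|+|\nabla u|\le Ck^2\eps$ in $Q_3\cap\{t\ge t_0\}$. Gronwall's inequality then gives \eqref{sizeU}.
\end{proof}

For a function $V$ with values in a complex Hilbert space, whose inner product is linear in the first argument, define the real vector field
\[
j(V):=\big(\Im\langle V_y,V\rangle,\,-\Im\langle V_x,V\rangle\big).
\]
Direct computation gives
\begin{equation}\label{jid}
\begin{gathered}
\big|\tfrac12\nabla|V|^2-j(V)\big|\le2|V|\,|\db V|,\qquad
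\dv j(V)=2\big(|\partial V|^2-|\db V|^2\big),\\
\nabla|V|^2\cdot j(V)=2\big(|\langle\partial V,V\rangle|^2-|\langle\db V,V\rangle|^2\big).
\end{gathered}
\end{equation}
The next lemma is the key interior estimate.

\begin{lemma}\label{lem:pos}
In $Q_4$ we have
\[
\Big|\nabla\log|U|-\frac{j(U)}{|U|^2}\Big|\le k,\qquad\dv\frac{j(U)}{|U|^2}\ge0.
\]
\end{lemma}

\begin{proof}
Define a linear contraction $S$ by $S(a_1,b,a_0,a_{-1},\dots):=(a_0,b,a_{-1},a_{-2},\dots)$, and put $V:=\kappa^{-1}\partial U$. By \eqref{ladder}, and since $\partial e^{iky}=\kappa e^{iky}=-\db e^{iky}$,
\[
\db U=-\kappa SU,\qquad SV=U,\qquad\text{and hence}\qquad|V|\ge|U|.
\]
The first claim now follows from \eqref{jid}. Let $\Pi$ be the orthogonal projection onto the orthogonal complement of $U$. By \eqref{jid},
\[
\dv\frac{j(U)}{|U|^2}=\frac{2\kappa^2}{|U|^2}\big(|\Pi V|^2-|\Pi SU|^2\big).
\]
Write $\Pi V=V-\zeta U$ with $\zeta\in\C$. If $|\zeta|\ge1$, then
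\[
|\Pi SU|\le|SU-\zeta^{-1}U|=|\zeta|^{-1}|S(\zeta U-V)|\le|\Pi V|.
\]
If $|\zeta|<1$, then $|\Pi SU|\le|SU-\bar\zeta U|=|S(U-\bar\zeta V)|\le|U-\bar\zeta V|$, and
\[
|V-\zeta U|^2-|U-\bar\zeta V|^2=(1-|\zeta|^2)(|V|^2-|U|^2)\ge0.
\]
In both cases $|\Pi SU|\le|\Pi V|$.
\end{proof}

We turn to the boundary. Let $T:=\{|x|<4,\ 0<t<4r\}$. Functions $\psi\in H^1(T)$ that vanish on the top and on the lateral sides of $T$ satisfy $k^2\int\psi^2\le16\delta^2\int\psi_y^2\le\frac14\int|\nabla\psi|^2$. Hence there is such a $\psi$ solving $-\Delta\psi-k^2\psi=k^2$ with the Neumann condition on all of $\Sigma_4$. Testing with its negative part shows that $\psi\ge0$. Put
\[
\varphi:=1+\psi,\qquad\ell:=\log\varphi,\qquad h:=\partial u-u\,\partial\ell=\varphi\,\partial(u/\varphi).
\]
Since $\varphi$ is a positive solution of the Helmholtz equation in $T$,
\begin{equation}\label{heq}
\partial\db\ell=-\kappa^2-|\partial\ell|^2,\qquad\db h=-\bar h\,\partial\ell.
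\end{equation}
Testing the equation for $\varphi$ with $\xi^2/\varphi$ gives $\int\xi^2|\nabla\ell|^2\le4\int|\nabla\xi|^2$ for Lipschitz $\xi$ vanishing near the top and the lateral sides. Together with Harnack's inequality and interior gradient estimates, this yields
\begin{equation}\label{ell}
\int_{\cC_j}|\nabla\ell|^2\le C\ \text{ for every cell},\qquad|\nabla\ell|\le C/t\ \text{ in the layer}.
\end{equation}
The following lemma straightens the boundary conditions, with constants independent of $E$.

\begin{lemma}\label{lem:comb}
There is a univalent holomorphic function $\Theta$ on $D$ with $|\arg\Theta'|<\pi$ and with the following properties.
\begin{enumerate}
\item The function $h/\Theta'$ is in $H^1$ of the layer and is continuous on its closure. Its real part vanishes on $\Sigma_2$.
\item The positive function
\[
\Lambda(z):=|\Theta'(z+ir)|+r^{-1}|\Theta(z)-\Theta(z+ir)|
\]
is in $H^1\cap L^\infty$ of the layer. In the layer and on every cell, respectively,
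\begin{equation}\label{Lam}
|\nabla\Lambda|\le Ck(\Lambda+|\Theta'|),\qquad\Lambda\le C(r/t)^C|\Theta'|,\qquad\int_{\cC_j}\frac{|\Theta'|^2}{\Lambda^2}\le Cr^2.
\end{equation}
\item For $r\le t\le2r$, the function $G:=\log\Lambda-\log\Theta'$ satisfies $|G|\le C$ and $|\nabla G|\le Ck$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Boundary behavior of $h$.} We work in the variable $w$, near the interval $I:=w(\Sigma_3)$. It splits into finitely many Dirichlet and Neumann intervals, whose common endpoints we call junctions. Both $u$ and $\varphi$ solve $\Delta_w\phi=-k^2|dz/dw|^2\phi$. By reflection, (W3), and $L^q$ regularity, there is $q'\in(1,2)$ such that $\varphi\in W^{2,q'}$ near every point of $I$, and $u\in W^{2,q'}$ near every point of $I$ other than a junction. In particular, $\nabla_w\ell\in L^p$ near $I$ for some $p>2$.

The function $\hat h:=h/w'=\partial_wu-u\,\partial_w\ell$ is square integrable near $I$, and it is in $W^{1,q'}$ away from the junctions. Its trace is real on the Neumann intervals and purely imaginary on the Dirichlet intervals. By \eqref{heq}, $\partial_{\bar w}\hat h=\alpha\hat h$ with $|\alpha|\le|\nabla_w\ell|$. Fix a small disc centered on $I$, extend $\alpha$ to it by $\alpha(\bar w)=\overline{\alpha(w)}$, and let $\beta$ be the Cauchy transform of $\alpha$ over this disc. Then $\beta\in W^{1,p}$ is continuous and real on $\R$, and $e^{-\beta}\hat h$ is holomorphic in the upper half of the disc.

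By Schwarz reflection, $e^{-\beta}\hat h$ extends holomorphically across $I$ away from the junctions. Near a junction $a$, its square extends to an integrable holomorphic function on a punctured disc, so the square has at most a simple pole. Hence $\hat h=O(|w-a|^{-1/2})$. Since $\partial_w(u/\varphi)=\hat h/\varphi$, the function $u/\varphi$ is continuous on $I$, is $C^1$ between the junctions, and vanishes at the junctions.

\emph{Construction of $\Theta$.} Let $(a_n,b_n)$ be the Neumann intervals in $I$. If both endpoints are junctions, Rolle's theorem gives a critical point $c_n\in(a_n,b_n)$ of $(u/\varphi)|_I$. Since $\hat h(c_n)$ is real, $\hat h(c_n)=0$. If an interval reaches an end of $I$, we prolong it beyond that end and choose $c_n$ in it outside $\bar I$. Define on $\UH$, with principal branches,
\[
\Phi(w):=\prod_n\frac{w-c_n}{\sqrt{w-a_n}\,\sqrt{w-b_n}},
\]
the empty product being $1$. The bounded harmonic function $\arg\Phi$ has boundary values $\pi/2$ on $(a_n,c_n)$, $-\pi/2$ on $(c_n,b_n)$, and $0$ elsewhere. Thus $\Re\Phi>0$. Since $\UH$ is convex, a primitive $\hat\Theta$ of $\Phi$ is univalent. Put $\Theta:=\hat\Theta\circ w$. Then $\Theta'=\Phi(w)w'$, and so $|\arg\Theta'|<\pi$.

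We have $h/\Theta'=\hat h/\Phi$. The holomorphic function $e^{-\beta}\hat h/\Phi$ is purely imaginary on $I$, apart from the junctions and the points $c_n$. It is bounded near each junction and is $o(|w-c_n|^{-1})$ near $c_n$. After reflection, these singularities are removable. Hence $\hat h/\Phi$ is locally $e^\beta$ times a function that is holomorphic across $I$. By the conformal invariance of the Dirichlet integral, this proves (1).

\emph{Estimates for $\Lambda$.} The function $\Theta$ is bounded and univalent on $Q_3$, so it lies in $H^1(Q_3)$. Hence $\Lambda$ is in $H^1\cap L^\infty$ of the layer. Koebe's theorem gives $|\Theta''/\Theta'|\le C/t$ in $D$. This implies the first two bounds in \eqref{Lam}. It also shows that $\Lambda$ is comparable to $|\Theta'|$ for $r\le t\le2r$, and (3) follows.

For the last bound in \eqref{Lam}, pick $z_*\in\cC_j$ with $t(z_*)=r$. Put $w_*:=w(z_*)$ and $M:=r|\Theta'(z_*)|$. By Koebe's theorem, $M$ is comparable to $|\Phi(w_*)|\Im w_*$, and
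\begin{equation}\label{Lamlow}
r\Lambda(z)\ge c\big(M+|\Theta(z)-\Theta(z_*)|\big),\qquad z\in\cC_j.
\end{equation}
We claim that
\begin{equation}\label{strip}
|\Re(\Theta(z)-\Theta(z_*))|\le CM,\qquad z\in\cC_j.
\end{equation}
By (W1), $w(\cC_j)\subset B(w_*,C\Im w_*)$. After a real affine change of $w$ and multiplication of $\Phi$ by a positive constant, we may assume $w_*=i$ and $|\Phi(i)|=1$. The Herglotz representation is
\[
\Phi(w)=i\lambda_1-i\lambda_2w+i\int_\R\Big(\frac1{w-\xi}+\frac\xi{1+\xi^2}\Big)d\mu(\xi),
\]
with $\lambda_1\in\R$, $\lambda_2\ge0$, and $\mu\ge0$. Evaluating at $i$ gives $|\lambda_1|\le1$ and $\lambda_2+\int(1+\xi^2)^{-1}d\mu\le1$. Integrating from $i$ to $w$, we find for $|w|\le C$ that
\[
\Re(\hat\Theta(w)-\hat\Theta(i))=O(1)-\int_\R\Big(\arg\frac{w-\xi}{i-\xi}+\frac{\xi(\Im w-1)}{1+\xi^2}\Big)d\mu(\xi).
\]
The integrand is $O((1+\xi^2)^{-1})$, which proves \eqref{strip}. Finally, \eqref{Lamlow}, \eqref{strip}, and the univalence of $\Theta$ give
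\[
\int_{\cC_j}\frac{|\Theta'|^2}{r^2\Lambda^2}\le C\int_{|\Re\zeta|\le CM}\frac{dA(\zeta)}{(M+|\zeta|)^2}\le C.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
\emph{Step 1: the modified amplitude.} Let $\chi$ be the continuous function of $t$ that equals $1$ for $t\le r$, equals $0$ for $t\ge2r$, and is affine in between. On $Q_2$ define
\[
Y:=e^{\chi G}\Big(u_1-\chi\big(\overline{u_{-1}}+\kappa^{-1}u\,\partial\ell\big)\Big),\qquad N:=|Y|^2+|W|^2,\qquad v:=\tfrac12\log N.
\]
Outside the layer, $Y=u_1$ and $v=\log|U|$. For $t\le r$ we have $Y=\kappa^{-1}\Lambda h/\Theta'$. By Lemma~\ref{lem:comb}, $Y\in H^1(Q_2)$, and $\Re Y$ has zero trace on $\Sigma_2$. Since $N\ge\eps^2$, also $v\in H^1(Q_2)$. Put
\[
\cE:=k+|\nabla\ell|+k|\Theta'|/\Lambda.
\]
We claim that in the layer and on every cell, respectively,
\begin{equation}\label{Ebound}
|\db Y|+|\nabla W|\le C\cE\sqrt N,\qquad\int_{\cC_j}\cE^2\le C.
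\end{equation}
The second bound follows from \eqref{ell} and \eqref{Lam}. To prove the first, recall that $|u|\le2|W|$. For $t\le r$, \eqref{heq} and the identity $\partial u=h+u\,\partial\ell$ give
\[
|\db Y|\le\big(|\nabla\log\Lambda|+|\nabla\ell|\big)|Y|,\qquad
|\nabla u|\le k\frac{|\Theta'|}{\Lambda}|Y|+2|\nabla\ell|\,|W|,
\]
and we use \eqref{Lam} and \eqref{gradW}. For $r\le t\le2r$ we have $|G|\le C$ and $|\nabla G|+|\nabla\ell|+|\nabla\chi|\le Ck$. Hence $N$ is comparable to $|U|^2$ there, and \eqref{ladder}, \eqref{gradW}, and \eqref{heq} give $|\db Y|+|\nabla W|\le Ck|U|$.

\emph{Step 2: a vector field without boundary flux.} Define
\[
J:=\frac{j(Y)+(1-\chi)j(W)}{N}.
\]
Outside the layer $J=j(U)/|U|^2$, and Lemma~\ref{lem:pos} applies. In the layer, \eqref{jid} and \eqref{Ebound} give $|\nabla v-J|\le C\cE$. Since $Y$ is scalar, \eqref{jid} also gives
\[
\dv\frac{j(Y)}N=\frac{|W|^2(|\nabla Y|^2-4|\db Y|^2)-\nabla|W|^2\cdot j(Y)}{N^2},
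\]
and
\[
\Big|\dv\frac{j(W)}N\Big|\le C\frac{|\nabla W|^2}N+\frac{2|Y||\nabla Y||W||\nabla W|}{N^2}.
\]
Using $|\nabla\chi|\le Ck$, \eqref{Ebound}, and Young's inequality, we obtain
\[
\dv J\ge\frac{|W|^2|\nabla Y|^2-4|Y||\nabla Y||W||\nabla W|}{N^2}-C\cE^2\ge-C\cE^2.
\]
Let $\mathbf 1$ denote the indicator function of the layer. We have shown that
\begin{equation}\label{J}
|\nabla v-J|\le k+C\cE\mathbf 1,\qquad\dv J\ge-C\cE^2\mathbf 1\qquad\text{in }Q_2.
\end{equation}
Moreover, for every bounded $\eta\in H^1(Q_2)$ that vanishes outside $Q_1$,
\begin{equation}\label{parts}
\int J\cdot\nabla\eta=-\int\eta\dv J,
\end{equation}
even though $\eta$ need not vanish on $\Sigma_1$. Indeed, if $(Y,W)$ is replaced by a smooth pair with $\Re Y=0$ near $\Sigma_2$, then $j(Y)$ and $1-\chi$ both vanish near $\Sigma_2$, and \eqref{parts} holds. Such pairs approximate $(Y,W)$ in $H^1$, and we may keep the entry $\eps e^{iky}$ of $W$ fixed so that $N\ge\eps^2$. The field $J$ is linear in the first derivatives of $(Y,W)$, the expression for $\dv J$ is at most quadratic in them, and the coefficients are bounded and depend continuously on $(Y,W)$. Hence $J$ converges in $L^2$ and $\dv J$ converges in $L^1$. This proves \eqref{parts}, and it also justifies the formulas for $\dv J$ above.

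\emph{Step 3: the mean value inequality.} Let $z_0\in Q_s$ with $t(z_0)\ge4r$, and put $w_0:=w(z_0)$. Define
\[
\eta:=\Psi(|w-w_0|)+\Psi(|w-\overline{w_0}|),\qquad
\Psi(\rho):=\begin{cases}\frac1{2\pi}\big(\log\frac\varrho\rho-\frac12+\frac{\rho^2}{2\varrho^2}\big),&\rho\le\varrho,\\0,&\rho>\varrho.\end{cases}
\]
Then $\eta\ge0$, and $\eta=0$ outside $Q_1$ by \eqref{choice}. In the variable $w$, the function $\eta$ has zero normal derivative on $\R$, and $-\Delta_w\eta=\delta_{w_0}-\sigma$ in $\UH$. Here $\sigma$ is the probability measure on $\UH$ with density
\[
(\pi\varrho^2)^{-1}\big(\mathbf 1_{B(w_0,\varrho)}+\mathbf 1_{B(\overline{w_0},\varrho)}\big).
\]
We regard $\sigma$ as a measure on $Q_1$. Since $v$ and $J$ are smooth near $z_0$, formula \eqref{parts} extends to this $\eta$ by truncation. Green's formula, \eqref{parts}, and \eqref{J} give
\begin{equation}\label{green}
v(z_0)-\int v\,d\sigma=\int\nabla v\cdot\nabla\eta\le k\int|\nabla\eta|+C\sum_j\int_{\cC_j}\big(\cE|\nabla\eta|+\cE^2\eta\big).
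\end{equation}
We have $|\nabla\eta|\le C|w'|/|w-w_0|$. Suppose that $X\subset D$ satisfies $\operatorname{diam}X\le C\operatorname{dist}(z_0,X)$. By (W1), $w(X)$ lies in an annulus about $w_0$ whose radii have bounded ratio, and therefore $\int_X|\nabla\eta|^2\le C$. Applied to dyadic annuli about $z_0$, this gives $\int|\nabla\eta|\le C$. It also applies to every cell, because $t(z_0)\ge4r$. By (W2), $\eta\le C(1+\log^+|z-z_0|^{-1})$, so that $\sum_j\sup_{\cC_j}\eta\le C/r$. With \eqref{Ebound}, the right-hand side of \eqref{green} is at most $Ck$. Hence
\begin{equation}\label{mean}
v(z_0)\le\int v\,d\sigma+Ck.
\end{equation}

\emph{Step 4: conclusion.} By \eqref{sizeU}, \eqref{ell}, and Lemma~\ref{lem:comb}, we have $v\le Ck+C\log(1/t)$ in $Q_1$. By (W2), $\log(1/t)\le C+C|\log\Im w|$, and so $\int\log(1/t)\,d\sigma\le C$. On $\{t\ge t_0\}$ we have $v\le Ck+\log\eps$ by \eqref{sizeU}, and this set has $\sigma$-measure at least $1/16$ by \eqref{choice}. Therefore \eqref{mean} gives $v(z_0)\le Ck+\frac1{16}\log\eps$. Since $|u|\le2e^v$, the proof is complete.
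\end{proof}

To prove the theorems, we need one more estimate, a standard interior one.

\begin{lemma}\label{lem:interior}
Let $X\subset\R^2$ be a bounded connected open set, $\omega\subset X$ a disc, and $K\subset X$ compact. There are $C>0$ and $\theta\in(0,1)$, depending only on these sets and on $k_0$, such that the following holds. If $u\in L^2(X)$ and $|\int u\,(\Delta+k^2)\phi|\le d\|\phi\|_{2,X}$ for all $\phi\in C_c^\infty(X)$, then
\[
\|u\|_{0,K}\le e^{Ck}(\|u\|_{0,\omega}+d)^\theta(\|u\|_{0,X}+d)^{1-\theta}.
\]
\end{lemma}

\begin{proof}
For $\phi\in C_c^\infty(X)$ and $g:=(\Delta+k^2)\phi$, integration by parts gives
\[
k^2\|\phi\|_{0,X}^2=-\Re\int g\,(x\cdot\nabla\bar\phi),\qquad\|\nabla\phi\|_{0,X}^2=-\Re\int g\,(x\cdot\nabla\bar\phi+\bar\phi).
\]
Hence $\|\phi\|_{2,X}\le Ck\|g\|_{0,X}$. By the Hahn--Banach theorem, there is $u'$ with $\|u'\|_{0,X}\le Ckd$ and $(\Delta+k^2)(u-u')=0$ in $X$. The function $(u-u')e^{kx_3}$ is harmonic in $X\times(-1,1)$. The three-ball inequality for harmonic functions, applied along finitely many chains of balls, gives the claim.
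\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:obs}]
In Steps 1 and 2 we replace $\Gamma_D$ by a finite union of closed arcs. No constant will depend on these arcs.

\emph{Step 1: eigenfunctions.} For $\tau\in[0,1]$, let $T_\tau:=-\Delta+\tau\mathbf 1_\omega$ be the self-adjoint operator with form domain $\cH$. We claim that
\begin{equation}\label{eig}
T_\tau u=k^2u,\quad k\ge k_0/2\qquad\Longrightarrow\qquad\|u\|_{0,\Omega}\le e^{Ck}\|u\|_{0,\omega}.
\end{equation}
We may assume that $u$ is real and $\|u\|_{0,\Omega}=1$. Then $\|\nabla u\|_{0,\Omega}\le k$. Put $\eps:=\|u\|_{0,\omega}$. Lemma~\ref{lem:interior} with $d=\eps$ gives $\|u\|_{0,K}\le e^{Ck}\eps^\theta$ on each fixed compact set $K\subset\Omega$.

Cover $\partial\Omega$ by the arcs $\Sigma_s$ of finitely many charts. These are obtained by rigid motions and dilations, and we choose them so that $Q_5\subset\Omega\setminus\omega$. The part of $\Omega$ outside the boxes $Q_s$ has compact closure in $\Omega$, and so do the sets $Q_4\cap\{t>t_0/2\}$. Proposition~\ref{prop:local} therefore gives $|u|\le e^{Ck}\eps^{\theta'}$ on each set $Q_s\cap\{t\ge4r\}$, for some $\theta'\in(0,\theta]$. Integration along vertical segments gives
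\[
\int_{Q_s\cap\{t<4r\}}u^2\le2\int_{Q_s\cap\{4r<t<8r\}}u^2+32r^2\int_{Q_s}|\nabla u|^2.
\]
Summing over the charts, we obtain $1\le e^{Ck}\eps^{2\theta'}+C_1\delta^2$, where $C_1$ does not depend on $\delta$. We fix $\delta$ with $C_1\delta^2\le1/2$, and \eqref{eig} follows.

\emph{Step 2: approximate eigenfunctions.} By analytic perturbation theory \cite[Chapter VII]{Ka76}, the eigenvalues of $T_\tau$ can be labeled as analytic functions $\lambda_n(\tau)$, with orthonormal eigenfunctions $\psi_n(\tau)$, and $\lambda_n'=\|\psi_n\|_{0,\omega}^2\ge0$. By \eqref{eig}, $\lambda_n'\ge e^{-Ck}$ whenever $|\lambda_n-k^2|\le k^2/2$.

Let $u\in\cH$ with $\|u\|_{0,\Omega}=1$, and put $\eps:=\|Pu\|_{\cH'}+\|u\|_{0,\omega}$. We show that $\eps\ge e^{-Ck}$, and we may assume that $\eps$ is smaller than a fixed constant. For each $\tau$ we have $\|(T_\tau-k^2)u\|_{\cH'}\le\eps$. Expanding $u$ in the basis $\psi_n(\tau)$, we find an index $n$ with $(\lambda_n(\tau)-k^2)^2\le\eps^2(1+\lambda_n(\tau))$. Hence
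\begin{equation}\label{near}
|\lambda_n(\tau)-k^2|\le Ck\eps\le k^2/2.
\end{equation}
For fixed $n$, the parameters $\tau$ satisfying \eqref{near} form an interval of length at most $e^{Ck}\eps$. Only indices with $\lambda_n(0)\le2k^2$ occur. By comparison with the Neumann Laplacian on $\Omega$, there are at most $Ck^2$ of them. Since the intervals cover $[0,1]$, we get $\eps\ge e^{-Ck}$. Together with $\|\nabla u\|_{0,\Omega}^2\le k^2\|u\|_{0,\Omega}^2+\|Pu\|_{\cH'}\|u\|_{1,\Omega}$, this proves \eqref{obs}.

\emph{Step 3: general $\Gamma_D$.} Write $\Gamma_D$ as an increasing union of sets $E_n$, each a finite union of closed arcs. The corresponding spaces $\cH_n$ decrease, and their intersection is $\cH$. Given $u\in\cH$, extend $Pu$ to a functional $\tilde F$ on $H^1(\Omega)$ with the same norm. Let $\hat u\in H^1(\Omega)$ represent the functional $\phi\mapsto\tilde F(\phi)+(k^2+1)\int u\bar\phi$ in the $H^1$ inner product. The orthogonal projection of $\hat u$ onto $\cH$ is $u$. Hence its projections $u^{(n)}$ onto $\cH_n$ converge to $u$ in $H^1(\Omega)$. On $\cH_n$ we have $Pu^{(n)}=\tilde F+(k^2+1)(u-u^{(n)})$. We apply Step 2 to $u^{(n)}$ and let $n\to\infty$.
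\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
Let $u$ solve \eqref{weak} with $\|u\|_{1,\Omega}=1$, and put $\eps:=\|F\|_{\cH'}$. We show that $\eps\ge e^{-Ck}$, and we may assume $\eps\le1$. Taking $v=u$ and imaginary parts gives $k\|u\|_{0,\Gamma_R}^2\le\eps$. Hence
\[
\|Pu\|_{\cH'}+\|u\|_{0,\Gamma_R}\le C\sqrt{k\eps}.
\]
Choose a disc $X$ centered on $\Gamma_0$ with $X\cap\partial\Omega\subset\Gamma_0$, and a disc $\omega$ with closure in $X\cap\Omega$. Extend $u$ by zero to $X\setminus\Omega$. Each $\phi\in C_c^\infty(X)$ restricts to an element of $\cH$, and
\[
\Big|\int_Xu\,(\Delta+k^2)\bar\phi\Big|=\Big|\int_{\Gamma_0}u\frac{\partial\bar\phi}{\partial\nu}-\langle Pu,\phi\rangle\Big|\le C\sqrt{k\eps}\,\|\phi\|_{2,X}.
\]
The extended function vanishes on a disc in $X\setminus\overline\Omega$. Lemma~\ref{lem:interior} therefore gives $\|u\|_{0,\omega}\le e^{Ck}\eps^{\theta/2}$, and Theorem~\ref{thm:obs} gives $1\le e^{Ck}\eps^{\theta/2}$.

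This proves the a priori bound, and with it uniqueness. Existence follows from G\aa rding's inequality and the Fredholm alternative. To obtain \eqref{main}, we subtract from $u$ an $H^1$ extension of $g_D$. This adds to $F$ a functional of norm at most $Ck^2\|g_D\|_{1/2,\partial\Omega}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:wave}]
The operator $\mathcal A$ generates a contraction semigroup in the energy norm. For real $k$, the equation $(\mathcal A+ik)(u,u')=(f_1,f_2)$ is equivalent to $u'=f_1-iku$ together with \eqref{weak} for
\[
F(v)=\int_\Omega(ikf_1-f_2)\bar v-\int_{\Gamma_R}f_1\bar v.
\]
This problem is uniquely solvable for $k>0$ by Theorem~\ref{thm:int}, for $k<0$ by conjugation, and for $k=0$ by the Poincar\'e inequality. Moreover, $\|(\mathcal A+ik)^{-1}\|\le e^{C|k|}$ for $|k|\ge1$. A bounded semigroup whose generator has no imaginary spectrum and obeys such a resolvent bound satisfies the stated decay estimate \cite{BD08,B98}.
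\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ext}]
Put $\Omega_\rho:=\Omega_+\cap B_\rho$. Apply Theorem~\ref{thm:obs} on $\Omega_{4R}$ to $\zeta u$, where $\zeta$ is a smooth cutoff that equals $1$ on $B_{2R}$ and is supported in $B_{3R}$. We take $\omega\subset B_{3R}\setminus B_{2R}$. Since $[\Delta,\zeta]u=2\dv(u\nabla\zeta)-u\Delta\zeta$, we get
\begin{equation}\label{ext1}
\|u\|_{1,\Omega_{2R}}\le e^{C_1k}\big(\|f\|_{0,\Omega_+}+\|u\|_{0,B_{3R}\setminus B_{2R}}\big).
\end{equation}
For $\rho\ge R$ we have $u=\sum_ma_mH_m(k\rho)e^{im\theta}$, where $H_m$ is the Hankel function of the first kind. Green's formula and the Wronskian identity give $4\sum|a_m|^2\le\|f\|_{0,\Omega_+}\|u\|_{0,\Omega_R}$.

Let $A\ge9R$. For $|m|\le Ak$ and $\rho\ge R$, the recurrence relation for Hankel functions gives $|H_m(k\rho)|\le C(1+2A/R)^{Ak}$. Now let $|m|>Ak$. The function $b(\rho):=|H_m(k\rho)|^2$ is decreasing by Nicholson's formula \cite[Section 13.73]{W44}. It satisfies $(\rho\partial_\rho)^2b\ge2(m^2-k^2\rho^2)b\ge m^2b$ for $\rho\le6R$. For $\rho'\in[R,4R/3]$ and $\rho\in[2R,3R]$, comparison on $[\rho',6R]$ gives
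\[
b(\rho)\le\Big(\big(\tfrac{\rho'}{\rho}\big)^{|m|}+\big(\tfrac{\rho}{6R}\big)^{|m|}\Big)b(\rho')\le2\big(\tfrac23\big)^{Ak}b(\rho').
\]
By Parseval's identity,
\[
\|u\|_{0,B_{3R}\setminus B_{2R}}^2\le e^{C(A)k}\|f\|_{0,\Omega_+}\|u\|_{0,\Omega_R}+C\big(\tfrac23\big)^{Ak}\|u\|_{0,\Omega_{2R}}^2.
\]
We insert this into \eqref{ext1} and choose $A$ so large that the last term is absorbed for all $k\ge k_0$. Young's inequality completes the proof.
\end{proof}

\end{document}
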